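\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\bf Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathbf J}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Arnold diffusion of point vortices\\ on the hyperbolic and Euclidean planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N\ge3$ point vortices of positive vorticity on the hyperbolic or Euclidean plane, and replace one of them by a small cluster of three equal vortices. We prove that the enlarged system has solutions leading from any neighbourhood of any configuration to any neighbourhood of any other configuration with the same momentum. These solutions exist on every sufficiently high energy level, and take a time polynomial in the inverse size of the cluster. In particular, five or more identical vortices exhibit Arnold diffusion, and every relative equilibrium of three or more positive vortices is destabilized by the splitting. Smooth solutions of the planar Euler equations make the same transitions.
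\end{abstract}

\section*{Introduction}

The nonlinear stability of relative equilibria of point vortices is usually deduced from the conservation of energy and momentum. Montaldi and Nava-Gaxiola \cite{MN} do this for two and three vortices on the hyperbolic plane, and find for example that every equilateral triangle of positive vortices is stable. A physical vortex has internal degrees of freedom, however, and one would like to know how much of this stability survives when they are restored. The simplest model replaces a vortex by a tight cluster.

The known results for clusters mostly point towards stability. Khanin \cite{Khanin} constructed a positive measure of quasi-periodic motions, and Ibrahim and Shen \cite{IS} recently proved stability of hierarchical configurations for polynomially long times. For the Euler equations, concentrated vorticity follows the point vortex motion for any fixed time \cite{MP}, and for much longer under further hypotheses \cite{BM,Donati,Meyer}. On the other hand, chaotic motion appears already with four vortices \cite{Ziglin,AP}. With five or more, the reduced system has at least three degrees of freedom, invariant tori no longer separate the energy levels, and one expects the instability discovered by Arnold \cite{Arnold}. This has been established in the $N$-body problem \cite{CFG}, but we know of no earlier proof for point vortices.

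Our result is that the instability occurs and is global. Take any $N\ge3$ positive vortices, and split one of them into three equal parts, arbitrarily close together. Then \emph{momentum is the only obstruction to passing from one configuration of the $N$ vortices to another} (Theorem~\ref{main}). The difference in energy, however large, is supplied by the expansion or contraction of the cluster. No vorticity is assumed small, there is no genericity hypothesis, and the $N$-vortex motion may be regular or chaotic.

The mechanism is the instability of the geodesic relative equilibrium of three vortices. Each time the cluster leaves this shape and returns to it, the other vortices receive a small kick. The kick is generated by the modulus of the strain at the cluster, and we can choose its sign. Steering slow variables by such choices is an idea of Br\"annstr\"om and Gelfreich \cite{BG} and of Gidea, de la Llave and Seara \cite{GLS}; see also \cite{DLS,GT}. Their theorems do not give our result. The first needs the fast system to be chaotic when the slow variables are frozen, and ours is integrable. The second needs recurrence on an invariant manifold, and ours is only locally invariant. We replace recurrence by a volume argument. We must also prove that the kicks and the vortex motion together give complete control, for every choice of positive vorticities.

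Sec.\,\ref{sec:geom} sets up the equations and states the main theorem with its consequences. In Sec.\,\ref{sec:control} we prove controllability, by studying complex collisions. The kicks are computed in Sec.\,\ref{sec:RE}, where the relevant Melnikov integral is found in closed form. Finally, in Sec.\,\ref{sec:diff} we assemble the kicks into true solutions.

\section{Geometry \& equations of motion}\label{sec:geom}

\paragraph{Phase space}
The surface is either the hyperboloid $\mathcal H_2$, with symmetry group $G=\mathsf{SL}(2,\mathbb R)$, or the Euclidean plane, with $G=\mathsf{SE}(2)$. Fix $N\ge3$ and $\Gamma_1,\dots,\Gamma_N>0$. The phase space $\M$ consists of the $N$-tuples $X=(X_1,\dots,X_N)$ of distinct points, and the symplectic form $\Omega$ is the sum of the area forms weighted by the $\Gamma_i$. With $d_{ij}$ the mutual distances, the Hamiltonians are, respectively \cite{Kimura,MN},
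\[
H=-\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log\tanh\frac{d_{ij}}2,\qquad
H=-\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log d_{ij}.
\]
We write $V_f$ for the Hamiltonian vector field of $f$.

\paragraph{Momentum map}
On $\mathcal H_2$ this is $\J=\sum\Gamma_iX_i$, and on the plane it is $\J=(\sum\Gamma_iX_i,\frac12\sum\Gamma_i|X_i|^2)$. It is a submersion on $\M$. Its component $J_0$ generating rotations about the origin $o$ is convex in the horizontal coordinates of the $X_i$. It follows that each non-empty level $\J^{-1}(\mu)$ is a sphere of dimension $2N-3$ with the collisions, of codimension two, removed. The sets $\{H\le E,\ J_0\le E\}$ are compact. The Casimir $C$ is the function of $\J$ equal to $\sum_{i<j}\Gamma_i\Gamma_j\cosh d_{ij}$ or $\sum_{i<j}\Gamma_i\Gamma_jd_{ij}^2$.

\paragraph{Strain}
The stream function of the vortices $2,\dots,N$ is harmonic near $X_1$. In an orthonormal frame its Hessian at $X_1$ is therefore $\zeta\mapsto\Re(S\zeta^2)$, for some complex number $S(X)$. We use the frame obtained by parallel transport along the geodesic from $o$. The function $F=|S|^2$ is independent of the frame and is $G$-invariant.

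\paragraph{Splitting a vortex}
The \emph{split system} has $N+2$ vortices, with vorticities
\[
\tfrac13\Gamma_1,\ \tfrac13\Gamma_1,\ \tfrac13\Gamma_1,\ \Gamma_2,\dots,\Gamma_N .
\]
One of its configurations is \emph{$\delta$-close to} $X\in\M$ if the first three vortices lie within $\delta$ of $X_1$, and the others lie within $\delta$ of $X_2,\dots,X_N$ respectively.

\begin{thm}\label{main}
On the hyperbolic or Euclidean plane, let $X,X'\in\M$ satisfy $\J(X)=\J(X')$, and let $\delta>0$. There is a constant $K$ such that, for every sufficiently small $\eps>0$, the split system has a solution of energy $\frac{\Gamma_1^2}{6\pi}\log\frac1\eps$ with the following properties.
\begin{enumerate}
\item It is $\delta$-close to $X$ at time $0$, and $\delta$-close to $X'$ at some time $t_*\le\eps^{-K}$.
\item Throughout $[0,t_*]$ the first three vortices form a cluster of diameter $O(\eps)$. Its moment of inertia is $(c+o(1))\,\eps^2\exp(12\pi H/\Gamma_1^2)$, where $c>0$ is constant and $H$ is evaluated with the cluster merged into one vortex.
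\end{enumerate}
\end{thm}

We may take $X$ to be any relative equilibrium, including a minimizer of $H$ on its momentum level. We may take $X'$ arbitrarily near a collision, so that $H(X')$ is arbitrarily large. Choosing $\Gamma_1=3$ and $\Gamma_2=\dots=\Gamma_N=1$ gives the following.

\begin{cor}
Consider five or more identical vortices, and let $A>0$. On every sufficiently high energy level there is a solution along which three of the vortices remain in a tight cluster, while the moment of inertia of this cluster is multiplied by more than $A$.
\end{cor}

\begin{cor}
Let $X,X'$ and $\delta$ be as in Theorem~\ref{main}, on the Euclidean plane. The Euler equations have a smooth solution with vorticity $\omega_1+\dots+\omega_N$, where $\omega_i\ge0$ is transported by the flow and has integral $\Gamma_i$, with the following properties. The support of $\omega_i$ lies within $\delta$ of $X_i$ at time $0$, lies within $\delta$ of $X_i'$ at a later time, and has diameter less than $\delta$ in between.
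\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $\delta/2$. Replace each of the $N+2$ vortices by a smooth non-negative blob with the same circulation, radius $\rho$ and height $O(\rho^{-2})$. By \cite{MP}, as $\rho\to0$ the supports of the blobs converge to the point vortices, uniformly on $[0,t_*]$.
\end{proof}

\begin{remark}
We split into equal parts because Lemma~\ref{triple} can then be proved by explicit integration. Unequal parts, vorticities of mixed sign and the sphere are not treated here. The exponent $K$ depends on $X,X'$ and $\delta$, and we do not estimate it.
\end{remark}

\paragraph{Coordinates near a triple collision}
Put $\gamma=\Gamma_1/3$. On the space of $\zeta\in\mathbb C^3$ with $\sum\zeta_k=0$, let $\Omega_\zeta$ be $\gamma$ times the sum of the area forms, and set
\[
I=\tfrac\gamma2\sum|\zeta_k|^2,\qquad q=\tfrac\gamma2\sum\zeta_k^2 .
\]
On the plane, let $X_1$ be the centre of the cluster and $\zeta$ the positions relative to it. The symplectic form of the split system is then $\Omega+\Omega_\zeta$.

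The same can be arranged on $\mathcal H_2$. The triples near $(o,o,o)$ whose momentum is a multiple of $o$ form a symplectic submanifold. The equivariant Darboux theorem gives it coordinates $\zeta$, equal to the normal coordinates to first order. In them the form is $\Omega_\zeta$, rotations and permutations act linearly, and the momentum is $(\Gamma_1+I)o$. Translate such a triple along the geodesic from $o$ to the point with polar coordinates $(r,\theta)$. The form becomes
\[
\Omega_\zeta+d\big((\Gamma_1+I)(\cosh r-1)\,d\theta\big).
\]
So we let $X_1$ be the point $(r_1,\theta)$ with $\Gamma_1(\cosh r_1-1)=(\Gamma_1+I)(\cosh r-1)$.

Now replace $\zeta$ by $\eps\zeta$ and subtract $\frac{\Gamma_1^2}{6\pi}\log\frac1\eps$ from the energy. By Taylor expansion the Hamiltonian is
\begin{equation}\label{ham}
h_\eps(\zeta)+H(X)+\eps^2W,\qquad W=I\,A(X)+\Re\big(S(X)q\big)+O(\eps),
\end{equation}
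with symplectic form $\Omega+\eps^2\Omega_\zeta$. Here $h_\eps=h_0+O(\eps^2)$ is invariant under rotations, and $h_0$ is the planar three-vortex Hamiltonian up to a constant. The function $A$ accounts for $r_1-r$, and vanishes on the plane. All terms are smooth in $\eps$. After dividing time by $\eps^2$ the equations are
\begin{equation}\label{fast}
\dot\zeta=V_{h_\eps}+\eps^2V_W^\zeta,\qquad \dot X=\eps^2V_H+\eps^4V_W^X,
\end{equation}
where the superscripts refer to $\Omega_\zeta$ and $\Omega$.

\section{Controllability}\label{sec:control}

This section concerns only the $N$-vortex system.

\begin{thm}\label{control}
For a dense set of values $\mu$ of $\J$, there is a dense open subset of $\J^{-1}(\mu)$ in which any two points are joined by finitely many arcs of trajectories of $\pm V_H$ and $\pm V_F$.
\end{thm}

Let $\mathcal D$ be the distribution spanned by $V_H$, $V_F$ and their iterated brackets. It lies in $\ker d\J$, and by analyticity it is preserved by both flows \cite{Nagano}. We show that $\mathcal D=\ker d\J$ generically, and then that the exceptional set does not separate a generic momentum level.

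\subsection{Complex collisions}

Let $z_i$ be the position of $X_i$ in the upper half plane or in $\mathbb C$, and regard $w_i=\bar z_i$ as an independent variable. Each of these two coordinates is the \emph{partner} of the other, and the partner of $p$ is written $p^*$. The complex phase space is $\mathbb C^{2N}$ for the plane. For $\mathcal H_2$ it is a product of complex quadrics $\{(z,w)\in\mathbb P^1\times\mathbb P^1:z\ne w\}$, and a polynomial means a polynomial in the ambient coordinates of the hyperboloids. We complexify $G$ as well.

Constant factors in $H$, $F$ and $\Omega$ are irrelevant here. On $\mathcal H_2$ we may take
\[
H=\sum_{i<j}\Gamma_i\Gamma_j\log\frac{(z_i-z_j)(w_i-w_j)}{(z_i-w_j)(w_i-z_j)},\qquad F=S_2S_{-2},
\]
where $S_k=\sum_{j\ge2}\Gamma_j\big(t(z_j)^k-t(w_j)^k\big)$ and $t(p)=(p-z_1)/(p-w_1)$. On the plane the denominators in $H$ are omitted, and
\[
F=\sum_{j\ge2}\frac{\Gamma_j}{(z_1-z_j)^2}\ \sum_{j\ge2}\frac{\Gamma_j}{(w_1-w_j)^2}.
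\]

The poles $\{p=q\}$ of $dH$ are the \emph{polar divisors}. On such a divisor the residue of $V_H$ moves only $p^*$ and $q^*$. We call its orbits \emph{lines}. They are straight in suitable canonical coordinates, so a polynomial restricts to a polynomial on each line.

We describe this in detail for $D=\{z_1=z_2\}$. On the plane, put
\[
x=z_1-z_2,\qquad w_1=w_0+s/\Gamma_1,\qquad w_2=w_0-s/\Gamma_2,
\]
and let $z_0$ be the weighted mean of $z_1,z_2$. On $\mathcal H_2$, do the same with $(z_i,w_i)$ replaced by the canonical pair $(1/z_i,\ z_iw_i/(z_i-w_i))$, for $i=1,2$. There we use $G$ to put $z_0=\infty$, so that the displayed formulae for $w_1,w_2$ hold on $D$.

We obtain canonical coordinates with $\{x,s\}=1$, and $s$ parametrizes the lines of $D$. The space of lines is the \emph{merged space} $\{X_1=X_2\}$. It consists of the vortices $0,3,\dots,N$, with $\Gamma_0=\Gamma_1+\Gamma_2$. The momentum is constant on each line.

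Let $\mathcal P$ be the set of coordinates $w_l$ with $l\ge3$, together with the $z_l$ in the hyperbolic case. Put $e_p=\Gamma_l$ if $p=w_l$, and $e_p=-\Gamma_l$ if $p=z_l$. Near $D$ write
\[
H=\Gamma_1\Gamma_2\log(xU),\qquad F=x^{-2}R .
\]
On $D$, up to a constant factor in $R$, we have
\begin{equation}\label{UR}
U=\kappa\,s\prod_{p\in\mathcal P}(w_1-p)^{e_p/\Gamma_2}(w_2-p)^{e_p/\Gamma_1},\qquad
R=\frac{\Gamma_2}{(w_1-w_2)^2}+\sum_{p\in\mathcal P}\frac{e_p}{(w_1-p)^2},
\end{equation}
where $\kappa$ is independent of $s$. As $s\to\infty$, the product $s^2R$ has a non-zero limit.

An \emph{admissible family} of lines is either the whole merged space, or an irreducible $G$-invariant hypersurface in it whose lines are not contained in another polar divisor. Primes denote derivatives in $s$.

\begin{lem}\label{line}
The following hold on a generic line of an admissible family.
\begin{enumerate}
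\item The function $U^2R$ is not constant.
\item Let $\xi$ be a vector tangent to the family, and let $c(s)$ be a polynomial such that
\begin{equation}\label{ode}
c'=c\,(\log U)'+\xi(\log U),\qquad -2c'=c\,(\log R)'+\xi(\log R).
\end{equation}
Then, after subtracting an infinitesimal symmetry from $c\,\partial_s+\xi$, we have $c=0$ and $\xi$ fixes $z_0,w_0,\kappa$ and every $p\in\mathcal P$. On $\mathcal H_2$ this means that $\xi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On the plane, $U$ grows faster than $s$, so $U^2R$ is unbounded. On $\mathcal H_2$ put $\beta=\sum e_pp$ and $g=\Gamma_1/\Gamma_2$. The coefficient of $1/s$ in the expansion of $\log(U^2R)$ at infinity is
\[
2\beta\,\big(g^{-1}-g+g(1+g)^2\big).
\]
This is non-zero unless the family is $\{\beta=0\}$. In that case $N\ge4$, the singular points in (\ref{UR}) are generically distinct, and $U^2R$ is infinite at $w_1=z_3$.

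(2) The equations are unchanged when a symmetry is subtracted, so we may assume that $\xi$ fixes $z_0$. At infinity $(\log R)'\sim-2/s$ and $\xi(\log R)$ is bounded. The second equation therefore gives $\deg c\le1$. Its residue at a pole $s_*$ of $R$ gives $c(s_*)=\xi(s_*)$.

The poles of $R$ are $0$ and the points $\Gamma_1(p-w_0)$, with one possible exception. If the family is $\{w_0=z_l\}$ on $\mathcal H_2$, the pole at $0$ may cancel. In that case take another $p\in\mathcal P$. The residue of the first equation gives $c(s_*)=\xi(s_*)$ at $s_*=-\Gamma_2(p-w_0)$ as well, and so again $c(0)=0$.

In all cases, then, $c=\theta s$ and $\xi(p-w_0)=\theta(p-w_0)$ for a constant $\theta$. This is the action of a symmetry fixing $z_0$. After it is subtracted, the first equation gives $\xi(\kappa)=0$.
\end{proof}

On the plane, for a vector $\xi$ that fixes all the $w$'s, the condition $\xi(\kappa)=0$ means $\xi(\psi)=0$, where
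\[
\psi(z)=\sum\Gamma_l\Gamma_m\log(z_l-z_m)
\]
is summed over the pairs of vortices in the merged space.

\subsection{The generic rank}

\begin{prop}\label{rank}
At a generic point, $\mathcal D=\ker d\J$.
\end{prop}

\begin{proof}
Let $\mathcal N$ be the symplectic orthogonal of $\mathcal D$. We must show that it consists of infinitesimal symmetries. Being algebraic, $\mathcal D$ and $\mathcal N$ extend as subbundles across the generic points of $D$. The bundle $\mathcal N$ annihilates $xU$, so it is tangent to $D$. It is invariant under $V_{xU}$, which is regular there and is a constant multiple of $U\partial_s$ on $D$.

Transport a vector of $\mathcal N$ along a generic line by this flow, and write the result as $c(s)\partial_s+\xi$. Since it commutes with $U\partial_s$, the first equation in (\ref{ode}) holds. Since it annihilates $(xU)^2F=U^2R$, so does the second. Eliminating $c'$ and using Lemma~\ref{line}(1) shows that $c$ is rational.

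By the first equation, $c$ can have poles only at the singular points of $U$. At each of these $R$ is either regular and non-zero or has a double pole, and the second equation then excludes a pole of $c$. So $c$ is a polynomial, and Lemma~\ref{line}(2) completes the proof on $\mathcal H_2$.

On the plane we are left with a variation $\xi$ of the $z$'s satisfying $\xi(\psi)=0$. Let $L=\sum\Gamma_l\Gamma_m$, summed as in $\psi$. The functions $\log(w_l-w_0)+\psi/L$ are $G$-invariant and constant on lines, and we have shown that $\mathcal N$ annihilates them. Their Hamiltonian fields thus lie in $\mathcal D$ along $D$ and are tangent to $D$. As $\mathcal D$ is involutive, $\mathcal N$ annihilates their Poisson brackets too. With $\psi_l=\Gamma_l^{-1}\partial\psi/\partial z_l$, this says that
\[
\xi(\psi_l-\psi_0)=\theta\,(w_l-w_0)
\]
with $\theta$ independent of $l$.

Take the centre of vorticity as origin, multiply by $\Gamma_lz_l$ and sum. By Euler's identity the left side becomes $-\xi(\psi)=0$, and the right side is a non-zero constant times $\theta C$. Hence $\theta=0$. Since $\sum\Gamma_l\psi_l=0$, the vector $\xi$ lies in the kernel of the Hessian of $\psi$. For real $z$ this Hessian is minus a graph Laplacian with positive weights. So for generic $z$ its kernel consists of translations.
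\end{proof}

\subsection{Invariant hypersurfaces}

Let $\mathcal Z$ be the algebraic set, off the polar divisors, where $\mathcal D$ has rank less than $2N-3$. It is invariant under both flows and under $G$. On the plane it is also invariant under dilations, and hence under $(z,w)\mapsto(\lambda z,w)$.

\begin{prop}\label{hyper}
Let $\Sigma$ be the closure of an irreducible component of $\mathcal Z$. If $\Sigma$ is a hypersurface invariant under complex conjugation, then $C$ is constant on $\Sigma$.
\end{prop}

\begin{proof}
Suppose that $C$ is not constant on $\Sigma$. The ideal of $\Sigma$ is generated by a real polynomial $P$. On $\mathcal H_2$ this is because $\Sigma$ has the same degree in $z_i$ as in $w_i$. On the plane $P$ is homogeneous.

\smallskip\emph{Step 1: corners.}
A \emph{corner} of a polar divisor $\{p=q\}$ is its intersection with another polar divisor which crosses its lines. Up to exchanging $p$ and $q$, it has the form $\{p=q,\ p^*=r\}$. Since $V_H$ is tangent to $\Sigma$, each component of $\Sigma\cap\{p=q\}$ is a corner or a union of lines. If no corner occurs, then $P$ has no zero on a generic line, and so is constant on every line.

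Let $x=y=0$ be the equations of a corner, so that $\{x,y\}\ne0$. Suppose that $V_f$ is tangent to $\Sigma$, and that near a generic point of the corner
\[
df=\alpha\,\frac{dx}x+\beta\,\frac{dy}y+\text{holomorphic},\qquad \alpha,\beta\ge0,\quad\alpha+\beta>0 .
\]
Then $\Sigma$ does not contain the corner. Indeed, a branch of $\Sigma$ would have a Puiseux expansion $y=ux^\nu$, with $\nu>0$ and $u$ a unit. The bracket of $f$ with $\log y-\nu\log x-\log u$ must vanish on the branch, but its leading term is $(\alpha+\nu\beta)\{x,y\}/xy$.

On the plane this applies to every corner, with $f=H$. On $\mathcal H_2$ it applies to every corner involving vortex $1$, with $f=-\log F$. Here each of $S_2$ and $S_{-2}$ either has a double pole on one of the two divisors or is generically regular and non-zero, and at least one has a pole. In both geometries it follows that $P|_D$ is a polynomial $P_0$ on the merged space.

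\smallskip\emph{Step 2: no component of $\{P_0=0\}$ is an admissible family.}
Suppose that one is, with local equation $\rho=0$ in the merged space. The branches of $\Sigma$ along it have Puiseux expansions $\rho=cx^\nu+\cdots$, or else $\rho\equiv0$. They are invariant under the Hamiltonian fields of $\log x+\log U$ and $\log x-\frac12\log R$. We have
\begin{equation}\label{puiseux}
\{\log x+\log U,\ cx^\nu\}=x^{\nu-1}\big(c'-\nu c\,(\log U)'\big)+\cdots,
\end{equation}
and likewise with $R^{-1/2}$ in place of $U$. The brackets with $\rho$ are bounded. If $\nu<1$, then $c$ is therefore proportional on the line both to $U^\nu$ and to $R^{-\nu/2}$, contrary to Lemma~\ref{line}(1).

So every branch has the form $\rho=cx+o(x)$, where $c$ satisfies (\ref{ode}) with $\xi=\{\,\cdot\,,\rho\}$. The mean of $c$ over the branches satisfies the same equations, and it is a polynomial in $s$. To see this, write the sum of the small roots in $\rho$ as a contour integral of $\rho\,\partial_\rho P/P$, and differentiate in $x$ at $x=0$, where $P$ is independent of $s$. Thus Lemma~\ref{line}(2) applies.

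We claim that $C$ is constant on the component. On $\mathcal H_2$ the vector $\xi$ is an infinitesimal symmetry, so $d\rho$ is a combination of the components of $d\J$. As the component is $G$-invariant, $d\rho$ is then proportional to $dC$ wherever $\J\ne0$. This proves the claim there.

On the plane, $\xi$ acts on the $w$'s as a symmetry does. With translation invariance this gives $\partial_z\rho=\theta\,\partial_zC$, where $\theta$ is proportional to the rotational part of that symmetry. Invariance under $z\mapsto\lambda z$ gives $\theta C=0$. Suppose that $C\not\equiv0$. Then $\theta=0$, so we can take $\rho=\rho(w)$, and $\xi$ is a variation of the $z$'s which is independent of $z$. It satisfies $\xi(\psi)=0$ for all $z$, so it is a translation. But it also fixes $\sum\Gamma_lz_l$, because the component is translation invariant. Hence $\xi=0$, which is absurd, and the claim follows.

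On a branch of $\Sigma$ we can now write $C=\text{const}+cx^\nu+\cdots$, with $\nu>0$ and $c\ne0$. Both flows conserve $C$, so (\ref{puiseux}) contradicts Lemma~\ref{line}(1) once more.

\smallskip\emph{Step 3: $P_0$ is constant.}
By Step 2, each component of $\{P_0=0\}$ has the form $\{z_0=p\}$ or $\{p=p'\}$, where $p,p'$ belong to vortices numbered at least $3$. The first is impossible, since $P_0$ is real and the conjugate family $\{w_0=p^*\}$ is admissible. The same reasoning applies with any $j\ge2$ in place of $2$, and gives
\begin{equation}\label{star}
\text{if $z_1=z_j$ and $P=0$, then two coordinates of vortices other than $1,j$ coincide.}
\end{equation}

Consider a corner $\{p=q,\ p^*=r\}$ not involving vortex $1$, and let $p$ belong to vortex $j$. By (\ref{star}), $P\ne0$ at its generic point with $z_1=z_j$. Together with Step 1, this shows that $\Sigma$ contains no corner at all. So $P$ is constant on the lines of every polar divisor.

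Suppose that $P_0$ vanishes on $\{p=p'\}$. Since $P_0$ is real, we may assume $p=w_l$. At a generic point with $z_1=z_2=z_l$ we have $P\ne0$, by (\ref{star}). The line of $\{z_2=z_l\}$ through this point stays in $D$, and $w_l$ takes the value $p'$ on it. So $P$ is not constant on that line, a contradiction. Thus $P_0$ has no zeros and is a non-zero constant. On the plane this is already impossible, since $P$ is homogeneous of positive degree.

\smallskip\emph{Step 4: the hyperbolic case.}
The rational function $V_H(P)/P$ is regular along $\Sigma$, by invariance. It is regular along the polar divisors, because $P$ is constant on their lines. It is also regular along the divisors at infinity $\{z_i=w_i\}$, where $V_H$ is regular and $\dot z_i,\dot w_i$ contain the factor $(z_i-w_i)^2$. It is therefore a constant. The constant is real, and it is zero because real trajectories are bounded.

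Hence $P$ is a first integral. Write $P-P_0=x^kQ$, with $k\ge1$ and $Q|_D\not\equiv0$. Then $Q/U^k$ is a first integral, so it is constant on the lines of $D$. But $Q$ is a polynomial in $s$, whereas $U$ is infinite at $w_1=z_3$. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{control}]
By Propositions~\ref{rank} and~\ref{hyper}, $\mathcal Z\cap\M$ lies in the union of finitely many levels of $C$ and a semialgebraic set of codimension at least two. For generic $\mu$ it therefore meets $\J^{-1}(\mu)$ in codimension at least two. The complement is connected, and $\mathcal D$ is its tangent bundle. The Chow--Rashevskii theorem gives the result.
\end{proof}

\section{Geodesic relative equilibria and their separatrices}\label{sec:RE}

\subsection{Three identical vortices}

We identify configurations of the cluster that differ by a cyclic permutation. Integrals of oscillating functions are taken in Abel's sense, as limits of $\int e^{-\varsigma|t|}q\,dt$ for $\varsigma\downarrow0$. The variables in the next proof are those of \cite{AP}.

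\begin{lem}\label{triple}
For fixed $I$, the geodesic relative equilibrium of $h_0$ is a non-degenerate saddle of the reduced system. It has a homoclinic loop, along which $\hat q=\int_{-\infty}^\infty q\,dt\ne0$.
\end{lem}

\begin{proof}
Put $\zeta_k=\alpha e^{2\pi ik/3}+\beta e^{-2\pi ik/3}$. Then $q$ is proportional to $\alpha\beta$, and the product of the mutual distances is proportional to $|d|$, where $d=\alpha^3-\beta^3$. After scaling we have $|\alpha|^2=1+v$ and $|\beta|^2=1-v$, and
\[
\dot\alpha=i\bar\alpha^2/\bar d,\qquad\dot\beta=-i\bar\beta^2/\bar d,\qquad |d|^2=2+6v^2-2\Re(\alpha^3\bar\beta^3).
\]
The geodesic configurations in question are $\alpha^3=-\beta^3$. They form three non-degenerate saddles of $|d|^2$, with value $4$, which are permuted cyclically.

On this level $\Re(\alpha^3\bar\beta^3)=3v^2-1$, and the equations give
\[
4\dot v^2=v^2(3-6v^2-v^4),\qquad\frac{d}{dt}\arg(\alpha\beta)=\frac{2-3v^2-v^4}{2(1-v^2)} .
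\]
Hence $v^{-2}=1+\frac2{\sqrt3}\cosh\sqrt3t$ on a separatrix. Up to a constant phase,
\[
\alpha\beta=e^{it}\,\frac{\cosh\big(\frac{\sqrt3}2t-\frac{i\pi}4\big)}{\cosh\big(\frac{\sqrt3}2t-\frac{i\pi}{12}\big)}
=\tfrac12e^{it}\Big(\sqrt3-i\tanh\big(\tfrac{\sqrt3}2t-\tfrac{i\pi}{12}\big)\Big).
\]
The Abel integral of $e^{it}$ is zero. For the second term, integrate by parts, shift the contour, and use $\int e^{iku}\operatorname{sech}^2(u/2)\,du=4\pi k/\sinh\pi k$. The result is
\[
\int_{-\infty}^\infty\alpha\beta\,dt=\frac{\pi\,e^{-\pi/(6\sqrt3)}}{\sqrt3\,\sinh(\pi/\sqrt3)}\ne0 .\qedhere
\]
\end{proof}

\subsection{The invariant manifold}

Fix a compact set $\K_0\subset\M$. Choose $E$ with $H,J_0\le E-1$ on $\K_0$, and put $\K=\{H\le E,\ J_0\le E\}$. In (\ref{ham}), multiply $H$ and $W$ by a compactly supported function of $X$ equal to $1$ near $\K$. The system remains Hamiltonian, and $X$ is frozen outside a compact set. Explicit formulae below refer to $X\in\K$, and the orbits we construct will stay there. We work on the zero level of (\ref{ham}), with the time of (\ref{fast}).

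For $\eps=0$, the states in which the cluster is a geodesic relative equilibrium form a normally hyperbolic manifold $\Lambda$. Its coordinates are $X$ and the angle $\phi$ of the cluster. On it $q=Ie^{2i\phi}$, and
\begin{equation}\label{size}
I=I_0(X)=\text{const}\cdot\exp\big(12\pi H(X)/\Gamma_1^2\big),\qquad\dot\phi=\omega(X)\ne0 .
\end{equation}
By Fenichel's theory \cite{Fenichel}, $\Lambda$ persists for small $\eps$, with its stable and unstable manifolds $W^s,W^u$ and their fibrations. All these objects have any prescribed finite smoothness, jointly with $\eps$. Let $\Phi^t$ be the flow on $\Lambda$.

\paragraph{Averaging}
On $\Lambda$ introduce $Y=X-\eps^4\Re\big(qV_S/2i\omega\big)$, where $V_S=V_{\Re S}+iV_{\Im S}$. The correction is the zero-mean primitive of the oscillating term in $\dot X$. After an $O(\eps^2)$ change of $\phi$, we get
\[
\frac{dY}{d\phi}=\eps^2\,\Xi_\eps(Y)+O(\eps^5),\qquad\Xi_0=V_H/\omega .
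\]
Let $\Psi^\theta$ be the flow of $\eps^2\Xi_\eps$.

We lift $\phi$ to $\mathbb R$, and \emph{label} an orbit on $\Lambda$ by its value of $Y$ at $\phi=0$. The return map to $\phi=0$ is
\[
f=\Psi^{2\pi}+O(\eps^5),\qquad\text{and so}\qquad Df=\id+O(\eps^2).
\]
It preserves the volume $\nu$ defined by the restriction of the symplectic form to this section. As $\eps\to0$, $\nu$ tends to the Liouville volume of $\M$.

\begin{lem}\label{adiabatic}
For every $K$, and all small $\eps$, an orbit on $\Lambda$ starting over $\K_0$ stays over the interior of $\K$ for $|t|\le\eps^{-K}$.
\end{lem}

\begin{proof}
This is the usual adiabatic invariance \cite{Kruskal}. Continue averaging until $\dot Y$ is independent of $\phi$ up to $O(\eps^{K+4})$. Integrate a primitive of the symplectic form over the circles of constant $Y$, and divide by $\eps^2$. The result is $\pm2\pi I+o(1)$, and by Poincar\'e's integral invariant it changes by $O(\eps^{K+2})$ in unit time. So $I$ changes by $o(1)$, and by (\ref{size}) so does $H$. The same is true of $J_0$, since the momentum of the split system is conserved.
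\end{proof}

\paragraph{Passages near $\Lambda$}
Near $\Lambda$ there are Fenichel coordinates $(a,b,p)$, with $|a|,|b|\le1$ and $p\in\Lambda$. In them $W^u=\{b=0\}$ and $W^s=\{a=0\}$, and $\dot p$ differs from the vector field on $\Lambda$ by $O(ab)$. The coordinate $a$ expands and $b$ contracts, at rates bounded below, whereas $\|D\Phi^t\|$ is at most a constant times $(1+t)e^{O(\eps^2t)}$.

We use the standard solution of Shilnikov's boundary value problem in this setting \cite{Deng,Schecter,GT}. There is $\lambda>0$, independent of $\eps$, with the following property. For $p\in\Lambda$ and large $w$, there is a unique orbit segment of duration $w$ in the chart, going from an \emph{entry} point $(a,1,p)$ to an \emph{exit} point $(1,b,p')$. Moreover
\begin{equation}\label{passage}
a,\quad b,\quad p'-\Phi^w(p)\quad\text{are } O(e^{-\lambda w}),\text{ with their first derivatives in }(p,w).
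\end{equation}
We call such a segment a \emph{passage}. The signs of $a$ and $b$ are chosen so that the loop of Lemma~\ref{triple} leaves through $a=1$ and returns through $b=1$.

\subsection{Excursions along the separatrix}

An orbit leaving from $(1,b,p)$, with $b$ small, follows the loop and returns to an entry point $(a,1,p')$. We call this segment an \emph{excursion}. Since (\ref{fast}) is an $O(\eps^2)$ perturbation, we have
\begin{equation}\label{global}
a=\eps^2m(p)+O(b)
\end{equation}
for a smooth function $m$. A zero of $m$ gives an orbit homoclinic to $\Lambda$, and hence a pair of labels, one for its past and one for its future. The resulting correspondence is the scattering map of \cite{DLS}.

\begin{prop}\label{kick}
Let $\mathcal U\subset\K_0$ be a small ball on whose closure $S\ne0$. There are two families of zeros of $m$ over $\mathcal U$, at which the derivative of $m$ along $\Phi^t$ is bounded away from zero. Their scattering maps are
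\[
\sigma_\pm=\Psi^{\Delta}\circ\big(\id+\eps^4Z_\pm+O(\eps^5)\big),\qquad Z_\pm=\pm|\hat q|\,V_{|S|}+\vartheta_\pm V_H .
\]
Here $\Delta$ is a constant, and $|\hat q|>0$ and $\vartheta_\pm$ are smooth functions on $\mathcal U$, all independent of $\eps$.
\end{prop}

\begin{proof}
For $\eps=0$, the function $\mathcal I=I-I_0(X)$ is a defining function of the separatrix within the energy level. Since $h_\eps$ conserves $I$, and $V_H$ conserves $I_0$, we have
\[
\dot{\mathcal I}=\pm2\eps^2\Im(Sq)+O(\eps^3),
\]
with the sign fixed by the orientation. On $\Lambda$, therefore, $\mathcal I/\eps^2$ is a function of $Y$ plus the zero-mean primitive of $\pm2\Im(Sq)$, up to $O(\eps)$.

Compare an orbit in $W^u$ or $W^s$ with its asymptotic orbit on $\Lambda$, and integrate the exponentially decaying difference of $\dot{\mathcal I}$. The zero-mean primitive is exactly what Abel integration assigns to the asymptotic orbit. So the values of $\mathcal I$ on $W^u$ and $W^s$ at the entry differ by $\pm2\eps^2\Im(S\hat q)+O(\eps^3)$. Thus $m$ is a non-vanishing multiple of $\Im(S\hat q)+O(\eps)$. By rotational symmetry $\hat q$ is proportional to $e^{2i\phi}$, and it is non-zero by Lemma~\ref{triple}. This gives two families of simple zeros, on which $S\hat q=\pm|S\hat q|+O(\eps)$.

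Let $p_-,p_+\in\Lambda$ be the points to which a homoclinic orbit is asymptotic, taken at the same instant. Make the same comparison for $\dot X$. The $X$-components of the homoclinic and asymptotic orbits differ by $O(\eps^4e^{-\lambda|t|})$, so the term $\eps^2V_H$ contributes $O(\eps^6)$. The term $\eps^4IV_A$ contributes $O(\eps^5)$, because $I$ is constant on the unperturbed loop. The definition of $Y$ again supplies the zero-mean primitive. Hence
\[
Y(p_+)-Y(p_-)=\eps^4\Re(\hat q\,V_S)+O(\eps^5)=\pm\eps^4|\hat q|\,V_{|S|}+O(\eps^5).
\]

Finally, $\phi(p_+)-\phi(p_-)=-\Delta+O(\eps^2)$. The number $\Delta$ is constant, because the three-vortex equations are invariant under rotation and scaling. On passing to labels, $\Delta$ produces the factor $\Psi^\Delta$, and the $O(\eps^2)$ term produces $\eps^4\vartheta_\pm V_H$. All these expansions are smooth in $\eps$, so they may be differentiated.
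\end{proof}

\section{Instability and diffusion}\label{sec:diff}

A single kick has size $\eps^4$, and it is too small for the argument below. We first combine many kicks into one exact volume-preserving map.

\subsection{Blocks of excursions}

\paragraph{Joining excursions and passages}
Fix one of the maps $\sigma=\sigma_\pm$, and write $Z=Z_\pm$. Let $Y\in\mathcal U$ and $|a|,|b|\le\eps^3$. By (\ref{global}) and the implicit function theorem, there is a unique excursion near the chosen zero of $m$ whose exit has label $Y$ and coordinate $b$, and whose entry has coordinate $a$. Let $\sigma(Y;a,b)$ be the label of its entry. Then $\sigma(Y;0,0)=\sigma(Y)$. The endpoints, and their derivatives in $Y$, are Lipschitz in $(a,b)$ with constant $O(\eps^{-2})$.

A passage of $n$ turns in $\phi$, starting with label $Y'$, ends with a label $f^n(Y')+e$. We call $u=(a,b,e)$ the \emph{data} of the passage. Parametrize passages by their entry point $p$ and the time $w$ which $\Phi^t(p)$ takes to reach the angle of the exit. Then (\ref{passage}) says that $u=\mathbf u(p,w)$, where $\mathbf u=O(e^{-\lambda w})$ in $C^1$.

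Now prescribe an initial label, a sequence of excursions, the numbers of turns between them, and arbitrary small data $u_j$ for these passages. This determines recursively all labels, entry points $p_j$ and times $w_j$. The excursions lie on one true orbit precisely when
\begin{equation}\label{fixed}
u_j=\mathbf u(p_j,w_j)\qquad\text{for every }j .
\end{equation}

\paragraph{Blocks}
Let $n=\lceil K_0\log(1/\eps)\rceil$, where $K_0$ is so large that $\|\mathbf u\|_{C^1}\le\eps^{20}$ for passages of $n$ turns. For small fixed $\tau>0$ put
\[
k=\lfloor\tau/(n\eps^2)\rfloor,\qquad\eta=k\eps^4\ \sim\ \frac{\tau\eps^2}{K_0\log(1/\eps)} .
\]
A \emph{block} consists of $k$ excursions of type $\sigma$, separated by passages of $n$ turns.

\begin{lem}\label{block}
Let $\mathcal U'$ be a ball with closure in $\mathcal U$, and let $\tau$ be small. For $Y$ near $\mathcal U'$ and $|a|,|b|\le\eps^{20}$ there is a block, depending continuously on $(Y,a,b)$, whose first exit has label $Y$ and coordinate $b$, and whose last entry has coordinate $a$. The label $T(Y;a,b)$ of this entry has Lipschitz constant $O(1)$ in $Y$ and $O(\eps^{-5})$ in $(a,b)$.

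The map $T=T(\,\cdot\,;0,0)$ is injective on $\mathcal U'$ and preserves $\nu$. There are an integer $j=O(\eps^{-2})$ and a number $\theta\in[0,2\pi)$ such that
\begin{equation}\label{Ttilde}
\widetilde T:=f^{-j}\circ T=\Psi^\theta\circ\big(\id+\eta\,(Z+O(\tau))\big).
\end{equation}
\end{lem}

\begin{proof}
Take data with $|u_i|\le\eps^{20}$ for the $k-1$ passages. Each step of the recursion for the labels is $O(n\eps^2)$-close to the identity in $C^1$. Any composition of these steps is therefore $O(\tau)$-close to the identity, and the labels stay in $\mathcal U$.

It follows that the $(p_i,w_i)$ depend on $Y,a,b$ and the data with Lipschitz constant $O(kn\eps^{-2})=O(\eps^{-4})$, in the supremum norm. So (\ref{fixed}) is a fixed point equation for a contraction, with constant $O(\eps^{16})$. This gives the block and the Lipschitz bounds. It also gives
\[
T=\sigma\circ(f^n\circ\sigma)^{k-1}+O(\eps^{15})\qquad\text{in }C^1 .
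\]
In particular $T$ is $O(\tau)$-close to the identity in $C^1$, and so is injective on the ball.

When $a=b=0$, the blocks extend to a smooth family of orbits homoclinic to $\Lambda$, and $T$ is its scattering map. The symplectic product of two tangent vectors to this family is constant in time. As $t\to\pm\infty$ these vectors approach the tangent vectors to the asymptotic families on $\Lambda$, at an exponential rate faster than the growth of the latter. So $T$ preserves the restricted symplectic form, as in \cite{DLS}, and hence preserves $\nu$.

For (\ref{Ttilde}), insert Proposition~\ref{kick} and $f=\Psi^{2\pi}+O(\eps^5)$, and move every factor $\Psi$ to the left. Their total angle is $\Theta=k\Delta+2\pi n(k-1)$, and $\eps^2\Theta=O(\tau)$. Each of the $k$ kicks is thereby changed to $\eps^4(Z+O(\tau))$. The remainders add up to $O(\eps^3)=o(\eta)$. Finally write $\Theta=2\pi j+\theta$.
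\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\paragraph{A word joining the two configurations}
Since $\J$ is a submersion, we may move $X$ and $X'$ slightly and assume that they are joined by a path as in Theorem~\ref{control}. Let $\K_0$ be a compact neighbourhood of this path. Its non-trivial arcs of $\pm V_F$ lie in $\{S\ne0\}$, since $V_F$ vanishes where $S=0$. On these arcs $\pm V_F$ is a positive multiple of $Z_\pm-\vartheta_\pm V_H$.

We can therefore approximate the path by finitely many forward arcs of $\pm\Xi_0$ and of fields $Z_\pm$, each of the latter inside a ball $\mathcal U'$ as in Lemma~\ref{block}. Let $\mathcal T$ be the finite set consisting of $\id$, $f$, $f^{-1}$ and the corresponding maps $\widetilde T$. Each is injective and preserves $\nu$ on its domain.

An arc of $\pm\Xi_0$ is approximated by $O(\eps^{-2})$ iterates of $f^{\pm1}$. For an arc of $Z$, apply $\widetilde T$ a number $O(1/\eta)$ of times, inserting $f^{-1}$ whenever the accumulated angle $\theta$ reaches $2\pi$. By (\ref{Ttilde}) this is Euler's method for $Z$, with total error $O(\tau)+o(1)$.

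Let $B'$ be the ball of radius $\delta/2$ about $X'$. We can now fix $\tau$, a small ball $B$ about $X$ and a constant $C_0$ such that, for all small $\eps$,
\begin{equation}\label{word}
\text{some composition of at most $C_0/\eta$ maps of $\mathcal T$ is defined on $B$ and sends it into $B'$.}
\end{equation}
This composition cannot be shadowed directly, since blocks must be separated by long passages, during which $Y$ may move anywhere in $\K$. The next step allows such passages to be inserted.

\paragraph{Growth of volume}
Fix $c_0>0$ with $C_0c_0<\nu(B)$ for all small $\eps$. Let $\ell=\lceil\nu(\K)/(c_0\eta)\rceil+1$. With a large constant $C_1$ to be chosen below, put
\[
n_i=\big\lceil\eps^{-3}(1+C_1\eps^2)^{\ell-i}\big\rceil,\qquad0\le i\le\ell .
\]
Since $\eps^2\ell=O(\log(1/\eps))$, the sum of the $n_i$ is at most a fixed power of $1/\eps$. This is the reason for using blocks. Define
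\[
\mathcal R_0=B,\qquad\mathcal R_{i+1}=B\cup f^{n_i}\Big(\bigcup_{g\in\mathcal T}g(\mathcal R_i)\Big),
\]
where each $g$ is applied on its domain.

Every point of $\mathcal R_i$ is obtained from a point over $\K_0$ by following $\Phi^t$ for a polynomial time. So $\mathcal R_i\subset\K$, by Lemma~\ref{adiabatic}. Since $f$ preserves $\nu$ and $\id\in\mathcal T$,
\[
\nu(\mathcal R_{i+1})\ge\nu(\mathcal R_i)+\max_{g\in\mathcal T}\nu\big(g(\mathcal R_i)\setminus\mathcal R_i\big).
\]
By the choice of $\ell$, there is some $i<\ell$ for which this maximum is at most $c_0\eta$.

Apply the composition in (\ref{word}) to $B\subset\mathcal R_i$, one factor at a time. The points which first leave $\mathcal R_i$ at a given factor have measure at most $c_0\eta$. Those which ever leave have measure at most $C_0c_0<\nu(B)$. Hence $\mathcal R_i$ meets $B'$.

Unwinding the definition, we obtain a sequence of labels which starts in $B$ and ends in $B'$. At each of a run of consecutive stages $i$, the label is moved by an element of $\mathcal T$ and then by $f^{n_i}$.

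\paragraph{Shadowing}
Collect the powers of $f$ in this sequence, including the factors $f^{-j}$ in the maps $\widetilde T$. It becomes a sequence of maps $T$ separated by powers of $f$. If no $T$ occurs, the required orbit lies on $\Lambda$. Otherwise, a block at stage $i$ is followed by at least $n_i/2$ turns, because $j=O(\eps^{-2})$ and $n_i\ge\eps^{-3}$. By (\ref{passage}), the true data of the passage after this block have size at most $e^{-c_1n_i}$, for a constant $c_1>0$.

Prescribe arbitrary data, within these bounds, for all passages between blocks. Take $b=0$ at the start of the first block, and $a=0$ at the end of the last. Run the recursion from the given initial label, using the maps $T(Y;a,b)$.

We have $Df=\id+O(\eps^2)$, and each block has a bounded Lipschitz constant in $Y$. So the data following stage $i$ alter all later labels by at most
\[
O(\eps^{-5})\,e^{-c_1n_i}\exp\Big(C_2\eps^2\sum_{l\ge i}n_l\Big),
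\]
where $C_2$ is independent of $C_1$. Now $\eps^2\sum_{l\ge i}n_l\le3n_i/C_1$. Choose $C_1\ge6C_2/c_1$. The total error is then $O(\ell\eps^{-5}e^{-c_1\eps^{-3}/2})$, which tends to zero. By induction along the sequence, the recursion is thus well defined and continuous, and stays within $o(1)$ of the original labels.

The right side of (\ref{fixed}) is therefore a continuous map of a finite product of closed balls into itself. Brouwer's theorem gives a fixed point, that is, a true orbit. Before the first block this orbit lies in $W^u$, and follows the orbit on $\Lambda$ which starts in $B$. After the last block it lies in $W^s$, and follows an orbit on $\Lambda$ which ends within $o(1)$ of $B'$.

Each long passage follows an orbit on $\Lambda$ that starts over $\K_0$, for a polynomial time. By Lemma~\ref{adiabatic} the whole segment stays where the Hamiltonian was not modified, so it is a solution of the split system. It has the stated energy, and its duration is at most $\eps^{-K}$ for some $K$. It stays within $o(1)$ of $\Lambda$ and the separatrix, so $I=I_0(X)+o(1)$ along it. With (\ref{size}), this gives the second assertion of the theorem. \qed

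\end{document}
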